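\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\e{\epsilon}
\def\Ric{\operatorname{Ric}}
\def\dv{\operatorname{div}}
\numberwithin{equation}{section}

\begin{document}

\title[Universal estimates and a Liouville theorem]{Universal estimates for doubly nonlinear heat equations with source, and a Liouville theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a weighted $L^2$-estimate for the operator $\Delta_p w+w^q$, valid for every Sobolev subcritical $q$ under a lower bound on the Ricci curvature. It comes from the nonlinear Bochner formula for the linearized $p$-Laplacian. We use it to prove a universal pointwise bound for solutions of $\partial_t u^k=\Delta_p u+u^q$. This gives the parabolic Liouville theorem and the type I blow-up rate, in the optimal range of exponents, for the porous medium equation, the degenerate $p$-Laplacian heat equation and Trudinger's equation with a power source. It also extends Quittner's Liouville theorem for the semilinear heat equation to all complete manifolds with nonnegative Ricci curvature.
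\end{abstract}
\maketitle

\section{Introduction}

In \cite{Q}, Quittner settled a long-standing conjecture by showing that
\begin{equation}\label{fujita}
u_t=\Delta u+u^q
\end{equation}
has no positive solution on $\R^n\times\R$ when $q>1$ and $(n-2)q<n+2$. By the work of Pol\'a\v cik, Quittner and Souplet \cite{PQS}, this yields bounds on local solutions, and on their blow-up rates, with constants independent of the solution. Quittner's argument rests on the monotonicity formula of Giga and Kohn \cite{GK}, which uses both the linearity of the diffusion and the geometry of $\R^n$.

This paper treats the same problem for
\begin{equation}\label{main}
\frac{\partial u^k}{\partial t}=\Delta_p u+u^q,\qquad \Delta_pu=\dv(|\nabla u|^{p-2}\nabla u),
\end{equation}
on a complete Riemannian manifold $(M^n,g)$, $n\ge2$. The case $k=1$ is the $p$-Laplacian heat equation, and $k=p-1$ is Trudinger's equation. For $p=2$ and $k=1/m$, the function $v=u^k$ solves the porous medium equation
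\begin{equation}\label{pme}
v_t=\Delta v^m+v^\beta,\qquad \beta=mq.
\end{equation}

For \eqref{pme} on $\R^n$, Ammar and Souplet \cite{AS} proved the Liouville theorem and the universal bounds for radial solutions throughout the range $1<\beta/m<(n+2)/(n-2)_+$. Without symmetry they needed a smaller range. Their method extends that of Bidaut-V\'eron \cite{BV}, who had treated \eqref{fujita} for $q<n(n+2)/(n-1)^2$. For doubly degenerate equations, universal blow-up bounds were obtained for exponents of Fujita type by Andreucci and Tedeev \cite{AT}. On manifolds, \eqref{fujita} has been studied by means of Li-Yau inequalities \cite{CCM, Lu}, again in smaller ranges. To our knowledge the full subcritical range has remained open in all of these settings.

Throughout, $p>1$, $p'=p/(p-1)$, and we assume
\begin{equation}\label{hyp}
q>p-1,\qquad (n-p)(q+1)<np,\qquad 0<k\le\min\Big\{\frac{q+1}{p'},\,2p-1\Big\}.
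\end{equation}
The last condition is automatic if $0<k\le p-1$, and it implies $k<q$. Put
\[
a=\frac{p}{q+1-p},\qquad b=a(q-k),\qquad r=2q+1-k,\qquad N_*=ar-b=a(q+1).
\]
The second condition in \eqref{hyp} says precisely that $n<N_*$. Unless otherwise indicated, $c$ and $C$ denote positive constants depending only on $n,p,q,k$.

Our starting point is the nonlinear Bochner formula of Kotschwar and Ni \cite{KN}, which relates $\Delta_p$ to its linearization. They used it to prove gradient estimates and an entropy formula for equations without a source. We use it to prove the following elliptic inequality, in which $w$ is not assumed to solve any equation.

\begin{theorem}\label{elliptic}
Assume \eqref{hyp}, and that $\Ric\ge-(n-1)\rho^{-2}$ on a ball $B_\rho$. Let $w\in W^{1,p}$ be positive and continuous in a neighborhood of $\overline B_\rho$, with $\Delta_pw\in L^2$ there. Let $0\le\eta\le1$ be supported in $\overline B_\rho$, with $|\nabla\eta|\le4/\rho$. Then, for an exponent $\ell=\ell(p,q,k)$,
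\begin{equation}\label{ell-est}
\int\eta^\ell\Big(w^{2q}+\frac{|\nabla w|^{2p}}{w^2}\Big)w^{1-k}
\le C\int\eta^\ell(\Delta_pw+w^q)^2w^{1-k}+C\rho^{-ar}|B_\rho|.
\end{equation}
\end{theorem}

The weight $w^{1-k}$ is dictated by the parabolic problem: it makes the first integral on the right the rate at which \eqref{main} dissipates energy. The integral identities of Gidas and Spruck \cite{GS} and of Serrin and Zou \cite{SZ} give inequalities of this type. As $q$ approaches the Sobolev exponent, however, they allow only one power of $w$ as a weight, and in general it is the wrong one. This is the origin of the restriction in \cite{BV}. Weights depending on the gradient through powers of a $P$-function are familiar in the critical elliptic problem; see Ou \cite{Ou}. The new ingredient here is a weight which depends on $|\nabla w|^p/w^{q+1}$ and stays \emph{between two positive constants}. It corrects the homogeneity of the identity without changing the norm on the right of \eqref{ell-est}.

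By a \emph{solution} of \eqref{main} we mean a continuous function $u\ge0$, with $\nabla u\in L^p_{\rm loc}$, which satisfies the equation in the sense of distributions. Our main result is as follows.

\begin{theorem}\label{universal}
Assume \eqref{hyp}, and that $\Ric\ge-(n-1)K^2$, $K\ge0$, on an open set $\Omega\subset M$. Let $u$ be a solution of \eqref{main} on $\Omega\times(T_1,T_2)$. Suppose that one of the following holds:
\[
{\rm(i)}\ \ u>0;\qquad {\rm(ii)}\ \ k=1;\qquad {\rm(iii)}\ \ p=2\text{ and }k<1.
\]
Then
\begin{equation}\label{univ-est}
u(x,t)\le C\Big(K^a+d(x,M\setminus\Omega)^{-a}+(t-T_1)^{-\frac1{q-k}}+(T_2-t)^{-\frac1{q-k}}\Big).
\end{equation}
\end{theorem}

No initial, boundary or growth condition is imposed, and the manifold may be collapsed. A term in \eqref{univ-est} is omitted when the corresponding distance is infinite. In particular, on a manifold with Ricci curvature bounded from below, every blow-up of a solution on $M\times(0,T)$ is of type I. Taking $K=0$, $\Omega=M$ and $(T_1,T_2)=\R$ gives the Liouville theorem.

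\begin{corollary}\label{liouville}
If $\Ric\ge0$ and \eqref{hyp} holds, then \eqref{main} has no positive solution on $M\times\R$. In cases {\rm(ii)} and {\rm(iii)} the only solution on $M\times\R$ is $u\equiv0$.
\end{corollary}

The upper bound on $q$ is optimal. If $(n-p)(q+1)\ge np$, then \eqref{main} has positive stationary solutions on $\R^n$ (see \cite{SZ}, and \cite{Z} for their classification in the critical case). The solution $c(T_2-t)^{-1/(q-k)}$ shows that the blow-up rate is optimal as well. For the porous medium equation, the result reads:

\medskip
{\it Let $m\ge1$, $\beta>m$ and $(n-2)\beta<(n+2)m$. On a complete manifold with $\Ric\ge0$, every nonnegative continuous weak solution of \eqref{pme} on $M\times(0,T)$ satisfies
$v\le C\big(t^{-1/(\beta-1)}+(T-t)^{-1/(\beta-1)}\big)$, and the only one on $M\times\R$ is zero.}
\medskip

For $m=1$ and $M=\R^n$ this is Quittner's theorem, of which we obtain a different proof. We do not treat fast diffusion beyond the range \eqref{hyp}, nor solutions with zeros outside cases (ii) and (iii).

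Theorem \ref{elliptic} is proved in Section 2. In Section 3 it is combined with the energy inequality to give an integral estimate for positive solutions. Section 4 extends this estimate to solutions with zeros, and Section 5 turns it into a pointwise one.

\section{The proof of Theorem \ref{elliptic}}

Write $\gamma=1-k$. We have $N_*>\max\{n,p\}$ and $q+1=N_*p/(N_*-p)$. Hence we can fix a real number $N$, slightly less than $N_*$, such that $N>\max\{n,p\}$ and
\begin{equation}\label{N}
\theta:=\frac{N(p-1)}{N-p}\le q<\frac{Np}{N-p}-1=\theta\Big(1+\frac{p'}N\Big).
\end{equation}
Put $\sigma=N/(N-1)$, so that $1<\sigma<\min\{2,p'\}$.

We first work with a smooth function $v>0$ and a regularized operator. For $\mu>0$ let
\[
h=|\nabla v|^2+\mu^2,\qquad X=h^{p/2-1}\nabla v,\qquad L=\dv X,\qquad Z=LX-\nabla_XX,
\]
\[
W_1=\langle X,\nabla v\rangle,\qquad W=p'\Big(W_1-\frac{h^{p/2}-\mu^p}{p}\Big).
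\]
By convexity, $W\ge0$. Both $W$ and $W_1$ are homogeneous of degree $p$ in $(|\nabla v|,\mu)$, and both equal $|\nabla v|^p$ when $\mu=0$. Therefore, for every $\e>0$,
\begin{equation}\label{WW}
|W-W_1|+\big|W-|\nabla v|^p\big|\le\e W+C_\e\mu^p,\qquad |X|^2\le C(W^{2/p'}+\mu^{2p-2}).
\end{equation}
At a given point, take an orthonormal frame with $\nabla v=|\nabla v|e_1$, and set
\[
X_{ij}=\langle\nabla_{e_j}X,e_i\rangle,\qquad H=\sum_{j\ge2}X_{jj}=L-X_{11},\qquad \Sigma=\sum_{j\ge2}X_{1j}X_{j1}.
\]

\begin{lemma}\label{bochner}
We have $\Sigma\ge0$, $|Z|^2\le C|X|^2(H^2+\Sigma)$, and
\begin{equation}\label{divZ}
\dv Z\le 2LH-\sigma H^2-2\Sigma-\Ric(X,X).
\end{equation}
Moreover,
\begin{equation}\label{products}
\begin{gathered}
\langle Z,\nabla v\rangle=W_1H,\qquad \langle X,\nabla W\rangle=p'W_1(L-H),\\
\langle Z,\nabla W\rangle=p'W_1\big(H(L-H)-\Sigma\big).
\end{gathered}
\end{equation}
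\end{lemma}

\begin{proof}
Let $A=\operatorname{id}+(p-2)h^{-1}\nabla v\otimes\nabla v$. In our frame $A=\operatorname{diag}(\lambda,1,\dots,1)$, with $\lambda$ between $1$ and $p-1$, and $\nabla X=h^{p/2-1}A\nabla^2v$. Thus $X_{1j}=\lambda X_{j1}$ and $X_{ij}=X_{ji}$ for $i,j\ge2$. In particular $\Sigma=\lambda\sum_{j\ge2}X_{j1}^2\ge0$.

The linearization of $v\mapsto L$ is $\mathcal L\phi=\dv(h^{p/2-1}A\nabla\phi)$, and $p\nabla_XX=h^{p/2-1}A\nabla h^{p/2}$. The Ricci identity gives the Bochner formula of \cite{KN} in the form
\[
\frac1p\mathcal L(h^{p/2})=\dv(\nabla_XX)=\sum_{i,j}X_{ij}X_{ji}+\Ric(X,X)+\langle X,\nabla L\rangle .
\]
Hence $\dv Z=L^2-\sum X_{ij}X_{ji}-\Ric(X,X)$. Since $N\ge n$,
\[
\sum_{i,j}X_{ij}X_{ji}\ge(L-H)^2+2\Sigma+\frac{H^2}{N-1},
\]
which proves \eqref{divZ}. The other assertions follow from
\[
Z=|X|\Big(He_1-\sum_{j\ge2}X_{j1}e_j\Big),\qquad \nabla W=p'|\nabla v|\sum_jX_{1j}e_j.\qedhere
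\]
\end{proof}

Next we construct the weight. For a function of $s\ge0$, a dot denotes $s\,d/ds$.

\begin{lemma}\label{weights}
There are smooth functions $\Psi>0$ and $\tau$ on $[0,\infty)$, with $\Psi$ constant and $\tau$ affine for large $s$, having the following property. Let $\psi=\dot\Psi/\Psi$, and for $\xi\in\R$ let
\[
y=\xi+\tau,\qquad S_0=-p'(1+\xi)-(q+1)s,
\]
\begin{equation}\label{P}
P(s,\xi)=-2\xi-\sigma\xi^2-\tau+qs\tau+\dot\tau S_0+y(\gamma s+\psi S_0).
\end{equation}
Then, for all $s\ge0$ and all $\xi$,
\begin{equation}\label{Pneg}
\sigma+p'\psi\ge c,\qquad P(s,\xi)\le-c\,(y^2+s+s^2).
\end{equation}
\end{lemma}

\begin{proof}
We take $\tau=\sigma^{-1}+\kappa(s)s$. Substituting $\xi=y-\tau$ in \eqref{P} gives
\begin{equation}\label{Py}
P=-(\sigma+p'\psi)y^2+(E-\psi D)y-G,
\end{equation}
where
\[
D=p'(1-\tau)+(q+1)s,\quad E=2(\sigma\tau-1)+\gamma s-p'\dot\tau,\quad G=\tau(\sigma\tau-1-qs)+\dot\tau D.
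\]
Set $\kappa_*=1/(p'-\sigma)$, and note that $\sigma\kappa_*=\theta$ and $p'\kappa_*=\theta+1$. In terms of $\kappa$,
\begin{align*}
D&=\frac{p'}N+(q+1-p'\kappa)s,\qquad E=\big(\gamma+(2\sigma-p')\kappa-p'\dot\kappa\big)s,\\
G&=\Big[\kappa\Big(1+\frac{p'}N\Big)-\frac q\sigma+\frac{p'}N\dot\kappa\Big]s
+\Big[\kappa\Big(1-\frac\kappa{\kappa_*}\Big)+(q+1-p'\kappa)\dot\kappa\Big]s^2,\\
\sigma D+p'E&=\frac{\sigma p'}N+\Big[\sigma(q+1)-p'k+p'\Big(1-\frac\kappa{\kappa_*}\Big)-p'^2\dot\kappa\Big]s .
\end{align*}

We shall use one value of $\kappa$ for small $s$ and another for large $s$. By the strict inequality in \eqref{N}, there is $\kappa_1\in(0,\kappa_*)$ with
\begin{equation}\label{k1}
\kappa_1\Big(1+\frac{p'}N\Big)>\frac q\sigma .
\end{equation}
Next consider
\begin{align*}
\mathcal D(\kappa)&=\big(\gamma+(2\sigma-p')\kappa\big)^2-4\sigma\kappa\Big(1-\frac\kappa{\kappa_*}\Big)\\
&=p'^2\kappa^2-2(p'\gamma+2\sigma k)\kappa+\gamma^2 ,
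\end{align*}
and let $\kappa_2=(p'\gamma+2\sigma k)/p'^2$. Then $p'\kappa_2>|\gamma|$. This is clear for $k\le1$. For $k>1$ it is equivalent to $k<p'\kappa_*=\theta+1$, and in fact $k\le(q+1)/p'<\theta$ by \eqref{hyp} and \eqref{N}. Hence
\begin{equation}\label{k2}
\mathcal D(\kappa_2)=\gamma^2-p'^2\kappa_2^2<0 .
\end{equation}
The first expression for $\mathcal D$ now shows that $\kappa_2\in(0,\kappa_*)$.

Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put
\[
\kappa(s)=\kappa_1+(\kappa_2-\kappa_1)\chi(\e\log s).
\]
The values of $\kappa$ lie in a compact subinterval of $(0,\kappa_*)$ independent of $\e$. Also $|\dot\kappa|\le C\e$, and $\kappa=\kappa_1$ for $s\le e^{1/\e}$. If $\e$ is fixed small enough, then for all $s\ge0$
\begin{equation}\label{three}
c(1+s)\le D\le C(1+s),\qquad \sigma D+p'E\ge c(1+s),\qquad G\ge c(s+s^2).
\end{equation}
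The first estimate follows from $q+1\ge p'\kappa_*$, and the second from $p'k\le q+1$. For the third, the coefficient of $s^2$ in $G$ is bounded below by a positive constant. The coefficient of $s$ is a positive constant for $s\le e^{1/\e}$, by \eqref{k1}. For $s\ge e^{1/\e}$ it is bounded independently of $\e$, so the quadratic term dominates.

By \eqref{Py} and \eqref{three}, the choice $\psi=E/D$ satisfies \eqref{Pneg} for all $s$. For $s\ge e^{2/\e}$ we have $\kappa=\kappa_2$, and the choice $\psi=0$ gives
\[
P=-\sigma y^2+\big(\gamma+(2\sigma-p')\kappa_2\big)sy-\kappa_2\Big(1-\frac{\kappa_2}{\kappa_*}\Big)s^2+O(s).
\]
The quadratic form on the right is negative definite by \eqref{k2}. So $\psi=0$ also satisfies \eqref{Pneg} for $s\ge s_1$, if $s_1$ is large. The conditions \eqref{Pneg} are affine in $\psi$, and therefore they hold for
\[
\psi=\big(1-\chi(s/s_1)\big)\frac ED .
\]
Since $\psi/s$ is smooth on $[0,\infty)$ and has compact support, we can take $\Psi(s)=\exp\int_0^s\psi(z)z^{-1}dz$.
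\end{proof}

\begin{remark}
For a radial Aubin-Talenti function in dimension $N$ one has $\xi=-(\sigma^{-1}+\kappa_*s)$, where $\xi$ and $s$ are the quantities defined below. This suggests the choice of $\tau$ for small $s$. The first term of $G$ is the only place in this section where subcriticality is needed.
\end{remark}

Now let
\[
s=\frac W{v^{q+1}},\qquad \hat s=\frac{W_1}{v^{q+1}},\qquad \xi=\frac H{v^q},\qquad \varphi=\frac{L+v^q}{v^q},
\]
and, for a constant $\delta>0$, define the smooth vector field
\[
Y=v^\gamma\Psi(s)\big(Z+v^q\tau(s)X\big)+\delta v^{\gamma+q}X .
\]

\begin{lemma}\label{divY}
Let $\mathcal E=v^\gamma(v^{2q}+W^2v^{-2}+H^2+\Sigma)$. There is $\delta=\delta(n,p,q,k)$ such that, if $\mu$ is sufficiently small in terms of $\inf v>0$, then
\begin{equation}\label{divY-est}
\dv Y\le-c\,\mathcal E+Cv^\gamma(L+v^q)^2-\Psi v^\gamma\Ric(X,X),\qquad |Y|^2\le Cv^\gamma|X|^2\mathcal E .
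\end{equation}
\end{lemma}

\begin{proof}
Put $S=S_0+p'\varphi$. By \eqref{products},
\begin{align*}
\langle X,\nabla\log v\rangle&=\hat sv^q,&\langle X,\nabla s\rangle&=\hat sSv^q,\\
\langle Z,\nabla\log v\rangle&=\hat s\xi v^{2q},&\langle Z,\nabla s\rangle&=\hat s(\xi Sv^{2q}-p'\Sigma).
\end{align*}
Together with \eqref{divZ}, this gives
\[
\dv Y\le v^{\gamma+2q}F-\Psi v^\gamma\Big[\Big(2+p'\hat s\frac{\Psi'}\Psi\Big)\Sigma+\Ric(X,X)\Big],
\]
where
\begin{align*}
F&=\Psi\Big[(\varphi-1)(2\xi+\tau)-\sigma\xi^2+\hat s\Big(q\tau+\tau'S+y\Big(\gamma+\frac{\Psi'}\Psi S\Big)\Big)\Big]\\
&\quad+\delta\big(\varphi-1+(\gamma+q)\hat s\big).
\end{align*}
Regard $F$ as a function of the independent variables $s,\hat s,\xi,\varphi$. When $\hat s=s$ and $\varphi=0$, it equals $\Psi P+\delta((\gamma+q)s-1)$. Since $c\le\Psi\le C$ and $|\tau|\le C(1+s)$, Lemma \ref{weights} lets us fix $\delta$ so that this value is at most $-c_0(1+s^2+\xi^2)$ for some $c_0>0$.

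Given $\e\in(0,1)$, \eqref{WW} shows that $|\hat s-s|\le\e(1+s)$ for small $\mu$. As $\tau'$ is bounded and $\Psi'$ has compact support, the general value of $F$ differs from the special one by at most
\[
C\e(1+s^2+\xi^2)+C|\varphi|(1+s+|\xi|).
\]
Also $2+p'\hat s\Psi'/\Psi\ge\sigma+p'\psi-C\e$. Fixing $\e$ small and using Young's inequality, we obtain the first estimate. The second follows from the bound on $|Z|$ in Lemma \ref{bochner}.
\end{proof}

The cut-off errors will be handled by an elementary inequality. If $\ell$ is large enough, then for all $v>0$, $z\ge0$, $\eta\in[0,1]$ and $\e>0$,
\begin{equation}\label{young}
\rho^{-2}\eta^{\ell-2}v^\gamma z^{2/p'}+\rho^{-b}\eta^{\ell-1}(z+v^{q+1})
\le\e\eta^\ell(v^r+v^{\gamma-2}z^2)+C_\e\rho^{-ar}.
\end{equation}
Indeed, Young's inequality bounds the left side by $\e\eta^\ell v^{\gamma-2}z^2$ plus multiples of
\[
\eta^{\ell-2p}v^{2p-1-k}\rho^{-2p},\qquad \eta^{\ell-2}v^{1+k}\rho^{-2b},\qquad \eta^{\ell-1}v^{q+1}\rho^{-b}.
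\]
Each of these is at most $\eta^{\ell-2p}v^j\rho^{-a(r-j)}$ for some $0\le j<r$, by \eqref{hyp}. A second application of Young's inequality gives \eqref{young}. We fix such an $\ell\ge2p$.

Multiply \eqref{divY-est} by $\eta^\ell$ and integrate. The term $\ell\eta^{\ell-1}|Y||\nabla\eta|$ is at most $\e\eta^\ell\mathcal E+C_\e\rho^{-2}\eta^{\ell-2}v^\gamma|X|^2$, and the curvature term is at most $C\rho^{-2}\eta^\ell v^\gamma|X|^2$. Using \eqref{WW}, and \eqref{young} with $z=W$, we find
\begin{equation}\label{smooth-est}
\int\eta^\ell(v^r+v^{\gamma-2}|\nabla v|^{2p})\le C\int\eta^\ell v^\gamma(L+v^q)^2+C\rho^{-ar}|B_\rho|+o(1).
\end{equation}
Here $o(1)\to0$ as $\mu\to0$, uniformly for $v$ between two fixed positive constants.

It remains to approximate $w$. Let $U\supset\overline B_\rho$ be a smooth precompact open set on whose closure $0<m_0\le w\le m_1$ and the hypotheses hold. Write $\|\cdot\|$ for the norm of $L^2(U)$. For each $j$ choose, in this order:
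\begin{itemize}
\item a bounded smooth $F_j$ with $\|F_j-\Delta_pw\|\le1/j$;
\item a number $\lambda_j\ge\max\{1,\,2\sup|F_j|/m_0\}$;
\item a smooth $w_j$ with values in $[m_0,m_1]$ and $\lambda_j\|w_j-w\|\le1/j$.
\end{itemize}
Let $v$ minimize
\[
\int_U\frac1p(|\nabla v|^2+\mu^2)^{p/2}+F_jv+\frac{\lambda_j}2(v-w_j)^2
\]
among functions in $w+W^{1,p}_0(U)$. By truncation, $m_0/2\le v\le m_1+m_0/2$. Comparison with $w$ bounds $\nabla v$ in $L^p$, uniformly in $j$ and $\mu\le1$. The Euler-Lagrange equation is $L=F_j+\lambda_j(v-w_j)$. Since it is nondegenerate, $v$ is smooth in $U$ by the $C^{1,\alpha}$-estimate of \cite{T} and Schauder theory.

Test the difference $L-\Delta_pw$ with $v-w$. The regularized flux is monotone, and at $\nabla w$ it converges in $L^{p'}$ to $|\nabla w|^{p-2}\nabla w$ as $\mu\to0$. Hence
\[
\lambda_j\|v-w\|^2\le\frac2j\|v-w\|+o(1)\qquad(\mu\to0).
\]
For a suitable $\mu=\mu_j\le1/j$ we therefore have $\lambda_j\|v-w\|\le3/j$, and so $\|L-\Delta_pw\|\le5/j$. As $j\to\infty$, the right side of \eqref{smooth-est} converges to that of \eqref{ell-est}, and the left side is lower semicontinuous. This proves Theorem \ref{elliptic}.

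\section{Integral estimate}

Write $Q_\rho=B_\rho(x_0)\times(t_0-\rho^b,t_0+\rho^b)$. In preparation for the next section, we allow an error in the source term.

\begin{proposition}\label{integral}
Assume \eqref{hyp}, and that $\Ric\ge-(n-1)\rho^{-2}$ on $B_\rho$. Let $w$ be a positive solution of
\begin{equation}\label{forced}
\partial_tw^k=\Delta_pw+\Gamma
\end{equation}
in a neighborhood of $\overline Q_\rho$, where $\Gamma$ is bounded. Then
\begin{equation}\label{int-est}
\iint_{Q_{\rho/2}}w^r\le C\rho^{-N_*}|B_\rho|+C\iint_{Q_\rho}(\Gamma-w^q)^2w^{1-k}.
\end{equation}
\end{proposition}

We begin with the energy inequality, which is standard for smooth solutions. In this section $X=|\nabla w|^{p-2}\nabla w$.

\begin{lemma}\label{energy}
We have $X\in L^2_{\rm loc}$ and $w_t\in L^2_{\rm loc}$. If $\zeta=\eta^\ell$, with $\eta\ge0$ Lipschitz and compactly supported, then
\begin{equation}\label{en-ineq}
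\iint kw^{k-1}w_t^2\,\zeta\le\frac1p\iint|\nabla w|^p\zeta_t+\iint\big(\Gamma\zeta-\langle X,\nabla\zeta\rangle\big)w_t .
\end{equation}
\end{lemma}

\begin{proof}
For $p\le2$ it is clear that $X\in L^2_{\rm loc}$. For $p>2$ we use the interior Calder\'on-Zygmund estimate (\cite{Mi}; see also \cite{BOR}). It states that if $\mathsf G(x,t)$ is a continuous, symmetric, positive definite matrix and $\Gamma$ is bounded, then weak solutions of
\[
v_t-\dv\big(\langle\mathsf GDv,Dv\rangle^{p/2-1}\mathsf GDv\big)=\Gamma
\]
in a Euclidean cylinder have $Dv\in L^j_{\rm loc}$ for every $j<\infty$. In local coordinates with $\det g=1$, the function $v=w^k$ solves this equation with $\mathsf G=(w^{1-k}/k)^{2/p'}g^{-1}$. So again $X\in L^2_{\rm loc}$.

We use the exponential time average, as in \cite{KL}. Fix a time $t_1$, prior to the support of $\zeta$, at which $\nabla w\in L^p$, and set
\[
w_\e(t)=e^{(t_1-t)/\e}w(t_1)+\frac1\e\int_{t_1}^te^{(t'-t)/\e}w(t')\,dt' .
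\]
Then $\partial_tw_\e=(w-w_\e)/\e$, and $w_\e\to w$ locally uniformly. Test \eqref{forced} with $(w-w_\e)\zeta/\e$. By the chain rule of Alt and Luckhaus \cite[Lemma 1.5]{AL}, the time derivative contributes
\[
\iint\frac{w^k-w_\e^k}{w-w_\e}\,|\partial_tw_\e|^2\zeta-\frac1\e\iint\zeta_t\int_{w_\e}^w(w^k-z^k)\,dz .
\]
The quotient in the first integral tends uniformly to $kw^{k-1}$. The second term is bounded in absolute value by
\[
\iint|w^k-w_\e^k|\,|\partial_tw_\e|\,|\zeta_t|=o(1)\,\|\zeta^{1/2}\partial_tw_\e\|_2 .
\]
By convexity and Jensen's inequality,
\[
\frac1\e\langle X,\nabla(w-w_\e)\rangle\ge\frac{|\nabla w|^p-(|\nabla w|^p)_\e}{p\e}=\frac1p\partial_t(|\nabla w|^p)_\e .
\]
It follows that
\begin{align*}
\iint\big(kw^{k-1}+o(1)\big)|\partial_tw_\e|^2\zeta&\le\frac1p\iint(|\nabla w|^p)_\e\zeta_t
+\iint\big(\Gamma\zeta-\langle X,\nabla\zeta\rangle\big)\partial_tw_\e\\
&\quad+o(1)\,\|\zeta^{1/2}\partial_tw_\e\|_2 .
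\end{align*}
Since $X\in L^2_{\rm loc}$, this bounds $\partial_tw_\e$ in $L^2_{\rm loc}$. Letting $\e\to0$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{integral}]
Take $0\le\eta\le1$ supported in $\overline Q_\rho$ and equal to $1$ on $Q_{\rho/2}$, with $|\nabla\eta|\le4/\rho$ and $|\eta_t|\le C\rho^{-b}$. Put $f=\partial_tw^k$, $e=\Gamma-w^q$, and
\[
I=\iint\eta^\ell(w^r+w^{\gamma-2}|\nabla w|^{2p}).
\]
For almost every $t$ we have $\Delta_pw+w^q=f-e\in L^2_{\rm loc}$. Applying Theorem \ref{elliptic} at these times and integrating gives
\begin{equation}\label{I1}
I\le C\iint\eta^\ell w^\gamma(f^2+e^2)+C\rho^{-N_*}|B_\rho| .
\end{equation}
In particular $I$ is finite.

In \eqref{en-ineq}, write $\Gamma=w^q+e$ and integrate $w^qw_t\zeta$ by parts. Since $kw_t=w^\gamma f$, the Cauchy-Schwarz inequality yields
\begin{align*}
\iint\eta^\ell w^\gamma f^2&\le C\iint\Big(\rho^{-b}\eta^{\ell-1}(|\nabla w|^p+w^{q+1})+\rho^{-2}\eta^{\ell-2}w^\gamma|\nabla w|^{2p-2}\Big)\\
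&\quad+C\iint\eta^\ell w^\gamma e^2 .
\end{align*}
By \eqref{young} with $z=|\nabla w|^p$, the first term on the right is at most $C\e I+C_\e\rho^{-N_*}|B_\rho|$. Substituting this in \eqref{I1} and taking $\e$ small, we obtain \eqref{int-est}.
\end{proof}

\section{Solutions with free boundaries}

We now show that the integral estimate holds in each case of Theorem \ref{universal}.

\begin{proposition}\label{nonneg}
Assume \eqref{hyp}, and that $\Ric\ge-(n-1)\rho^{-2}$ on $B_\rho$. Let $u$ be a solution of \eqref{main} in a neighborhood of $\overline Q_\rho$, and suppose that {\rm(i)}, {\rm(ii)} or {\rm(iii)} holds. Then
\begin{equation}\label{u-int}
\iint_{Q_{\rho/2}}u^r\le C\rho^{-N_*}|B_\rho| .
\end{equation}
\end{proposition}

\begin{proof}
Case (i) is Proposition \ref{integral} with $\Gamma=u^q$. In case (ii), apply that proposition to $w=u+\e$ and $\Gamma=u^q$, and let $\e\to0$.

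In case (iii) we use the classical lifting and uniqueness arguments for the porous medium equation \cite[Chapter 5]{V}. Take a cylinder $U\times(t_1,t_2)\supset\overline Q_\rho$, with $U$ smooth, whose closure is a compact subset of the domain of $u$. Choose smooth functions $\phi_j\ge1/j$ converging to $u$ uniformly and in $L^2(t_1,t_2;H^1(U))$. Choose smooth $\Gamma_j\ge0$ converging uniformly to $u^q$. Let $w_j$ solve
\[
\partial_tw_j^k=\Delta w_j+\Gamma_j,\qquad w_j=\phi_j\ \text{ on the parabolic boundary}.
\]
The maximum principle gives $w_j\ge1/j$ and an upper bound independent of $j$. The problem is therefore nondegenerate, and $w_j$ exists, is smooth in the interior, and has $w_j-\phi_j\in L^2(t_1,t_2;H^1_0(U))$ \cite[Chapter V]{LSU}.

Let $P_j(t)=\int_{t_1}^t(w_j-\phi_j)$ and $S_j(t)=\int_{t_1}^t(\phi_j-u)$. Integrating the difference of the two equations in time shows that
\[
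w_j^k-u^k-\Delta(P_j+S_j)\to0\quad\text{uniformly}.
\]
Test this with $\partial_tP_j=w_j-\phi_j$, and integrate the term containing $S_j$ by parts in time. For every $t$ we get
\[
\int_{t_1}^t\!\int_U(w_j^k-u^k)(w_j-u)+\frac12\|\nabla P_j(t)\|_2^2\le o(1)\Big(1+\sup_{t'}\|\nabla P_j(t')\|_2\Big),
\]
with $o(1)$ independent of $t$. Taking the supremum over $t$ shows that the left side tends to zero. Hence $w_j\to u$ in measure. As $k<1$, the functions $(\Gamma_j-w_j^q)^2w_j^{1-k}$ are uniformly bounded, and they tend to zero in measure. So \eqref{int-est} passes to the limit.
\end{proof}

If $\Ric\ge0$, then $|B_\rho|\le C\rho^n$. Since $n<N_*$, letting $\rho\to\infty$ in \eqref{u-int} already proves Corollary \ref{liouville}.

\section{Pointwise estimate}

To prove Theorem \ref{universal} we select a point at which $u$ is almost maximal on its own scale, in the spirit of the doubling argument of \cite{PQS}. No limit of manifolds is required, because \eqref{u-int} is local. We first record a consequence of De Giorgi's iteration.

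\begin{lemma}\label{degiorgi}
Suppose that $\Ric\ge-(n-1)$ on $B_4(x_0)$. Let $u\le\Lambda_0$ be a solution of \eqref{main} on $Q_1$ with $u(x_0,t_0)=1$. Then
\[
\iint_{Q_1}u^r\ge c_1|B_1|,\qquad c_1=c_1(n,p,q,k,\Lambda_0)>0 .
\]
\end{lemma}

\begin{proof}
Normalize the measure so that $|B_1|=1$, and let constants depend on $\Lambda_0$. Under the curvature assumption, the Sobolev inequality
\[
\|\phi\|_{n/(n-1)}\le C(\|\nabla\phi\|_1+\|\phi\|_1)
\]
holds for $\phi$ supported in $B_1$ \cite{MSC}. By H\"older's inequality, a function $\phi\ge0$ supported in $Q_1$ then satisfies
\begin{equation}\label{sob}
\iint\phi^{1+1/n}\le C\Big(\sup_t\int\phi\Big)^{1/n}\iint(|\nabla\phi|+\phi).
\end{equation}

Let $\varrho_j=\frac12+2^{-j-1}$ and $l_j=\frac34-2^{-j-2}$, and let $A_j$ be the measure of $\{u>l_j\}\cap Q_{\varrho_j}$. Let $\eta_j$ be a cut-off function between $Q_{\varrho_{j+1}}$ and $Q_{\varrho_j}$, with derivatives bounded by $C2^j$. For $l_j\le u\le\Lambda_0$, the integral $\int_{l_j}^uz^{k-1}(z-l_j)\,dz$ is comparable to $(u-l_j)^2$. Testing \eqref{main} with $(u-l_j)_+\eta_j^p$ therefore gives
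\[
\sup_t\int(u-l_j)_+^2\eta_j^p+\iint|\nabla(u-l_j)_+|^p\eta_j^p\le C^{j+1}A_j .
\]
Apply \eqref{sob} to $\phi=(u-l_j)_+^2\eta_j^p$, using $|\nabla u|\le1+|\nabla u|^p$. The result is $A_{j+1}\le C^{j+1}A_j^{1+1/n}$. If $A_0$ were below a fixed positive constant, we would have $A_j\to0$, and hence $u\le3/4$ on $Q_{1/2}$. This is false at the center. So $A_0\ge c$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{universal}]
Since $a/b=1/(q-k)$, it suffices to show that $u(x_0,t_0)\le CR^{-a}$ whenever $\overline Q_R\subset\Omega\times(T_1,T_2)$ and $KR\le1$. We may assume that $u(x_0,t_0)>0$. Let $\alpha=\max\{a,a/b\}$, and for $0\le\varrho\le1$ let
\[
\mathcal C_\varrho=\{(x,t):\ d(x,x_0)\le\varrho R,\ |t-t_0|\le\varrho R^b\}.
\]
Choose $\varrho_1$ and $z_1\in\mathcal C_{\varrho_1}$ to maximize $(1-\varrho)^\alpha u(z)$ over all pairs with $z\in\mathcal C_\varrho$. Put
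\[
\Lambda=u(z_1),\qquad \e=\frac{1-\varrho_1}2,\qquad \rho=\e^{\alpha/a}R .
\]
Then $\rho\le\e R$ and $\rho^b\le\e R^b$. So the cylinder $\overline Q_\rho$ centered at $z_1$ lies in $\mathcal C_{\varrho_1+\e}$, and by maximality
\begin{equation}\label{pick}
u\le2^\alpha\Lambda\ \text{ on }Q_\rho,\qquad \Lambda\rho^a\ge2^{-\alpha}u(x_0,t_0)R^a .
\end{equation}

Equation \eqref{main} is preserved by the rescaling
\[
\tilde u=\Lambda^{-1}u,\qquad \tilde g=\Lambda^{2/a}g,\qquad \tilde t=\Lambda^{q-k}t,
\]
which takes $Q_\rho$ to $Q_{\tilde\rho}$ with $\tilde\rho=\Lambda^{1/a}\rho$. On this cylinder $\tilde u\le2^\alpha$, $\tilde u=1$ at the center, and $\Ric\ge-(n-1)\tilde\rho^{-2}$. If $\tilde\rho\ge4$, then Lemma \ref{degiorgi}, Proposition \ref{nonneg} and the Bishop-Gromov inequality give
\[
c|B_1|\le\iint_{Q_{\tilde\rho/2}}\tilde u^r\le C\tilde\rho^{-N_*}|B_{\tilde\rho}|\le C\tilde\rho^{\,n-N_*}|B_1| .
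\]
Since $n<N_*$, we conclude in any case that $\tilde\rho\le C$, that is, $\Lambda\rho^a\le C$. The theorem now follows from \eqref{pick}.
\end{proof}

\begin{thebibliography}{CCM}

\bibitem[AL]{AL} H. W. Alt and S. Luckhaus, \emph{Quasilinear elliptic-parabolic differential equations}, Math. Z. \textbf{183} (1983), 311--341.

\bibitem[AS]{AS} K. Ammar and Ph. Souplet, \emph{Liouville-type theorems and universal bounds for nonnegative solutions of the porous medium equation with source}, Discrete Contin. Dyn. Syst. \textbf{26} (2010), 665--689.

\bibitem[AT]{AT} D. Andreucci and A. F. Tedeev, \emph{Universal bounds at the blow-up time for nonlinear parabolic equations}, Adv. Differential Equations \textbf{10} (2005), 89--120.

\bibitem[BV]{BV} M.-F. Bidaut-V\'eron, \emph{Initial blow-up for the solutions of a semilinear parabolic equation with source term}, \'Equations aux d\'eriv\'ees partielles et applications, Gauthier-Villars, Paris, 1998, 189--198.

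\bibitem[BOR]{BOR} S.-S. Byun, J. Ok and S. Ryu, \emph{Global gradient estimates for general nonlinear parabolic equations in nonsmooth domains}, J. Differential Equations \textbf{254} (2013), 4290--4326.

\bibitem[CCM]{CCM} D. Castorina, G. Catino and C. Mantegazza, \emph{Semilinear Li and Yau inequalities}, Ann. Mat. Pura Appl. \textbf{202} (2023).

\bibitem[GS]{GS} B. Gidas and J. Spruck, \emph{Global and local behavior of positive solutions of nonlinear elliptic equations}, Comm. Pure Appl. Math. \textbf{34} (1981), 525--598.

\bibitem[GK]{GK} Y. Giga and R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. \textbf{38} (1985), 297--319.

\bibitem[KL]{KL} J. Kinnunen and P. Lindqvist, \emph{Pointwise behaviour of semicontinuous supersolutions to a quasilinear parabolic equation}, Ann. Mat. Pura Appl. \textbf{185} (2006), 411--435.

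\bibitem[KN]{KN} B. Kotschwar and L. Ni, \emph{Local gradient estimates of $p$-harmonic functions, $1/H$-flow, and an entropy formula}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 1--36.

\bibitem[LSU]{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem[Lu]{Lu} Z. Lu, \emph{Differential Harnack inequalities for semilinear parabolic equations on Riemannian manifolds I: Bakry-\'Emery curvature bounded below}, J. Differential Equations \textbf{377} (2023).

\bibitem[MS]{MSC} P. Maheux and L. Saloff-Coste, \emph{Analyse sur les boules d'un op\'erateur sous-elliptique}, Math. Ann. \textbf{303} (1995), 713--740.

\bibitem[Mi]{Mi} M. Misawa, \emph{$L^q$ estimates of gradients for evolutional $p$-Laplacian systems}, J. Differential Equations \textbf{219} (2005), 390--420.

\bibitem[Ou]{Ou} Q. Ou, \emph{On the classification of entire solutions to the critical $p$-Laplace equation}, Math. Ann. \textbf{392} (2025).

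\bibitem[PQS]{PQS} P. Pol\'a\v cik, P. Quittner and Ph. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. II. Parabolic equations}, Indiana Univ. Math. J. \textbf{56} (2007), 879--908.

\bibitem[Q]{Q} P. Quittner, \emph{Optimal Liouville theorems for superlinear parabolic problems}, Duke Math. J. \textbf{170} (2021), 1113--1136.

\bibitem[SZ]{SZ} J. Serrin and H. Zou, \emph{Cauchy-Liouville and universal boundedness theorems for quasilinear elliptic equations and inequalities}, Acta Math. \textbf{189} (2002), 79--142.

\bibitem[T]{T} P. Tolksdorf, \emph{Regularity for a more general class of quasilinear elliptic equations}, J. Differential Equations \textbf{51} (1984), 126--150.

\bibitem[V]{V} J. L. V\'azquez, \emph{The porous medium equation. Mathematical theory}, Oxford University Press, 2007.

\bibitem[Z]{Z} Y. R.-Y. Zhang, \emph{Critical $p$-Laplace equations with monotone coefficients: Liouville classification and a Schoen-type Harnack inequality}, arXiv:2608.09113.

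\end{thebibliography}

\end{document}
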